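\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\title{Online Vertex Cover under Random-Order and Batched Edge Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newcommand{\ALG}{\textsc{Alg}}
\newcommand{\OPT}{\textsc{Opt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}
\maketitle

\begin{abstract}
We show that the factor $2$ for online vertex cover cannot be improved by a constant even when the edges of a simple bipartite graph arrive in uniformly random order. This strengthens the adversarial-order theorem of Tang and Zhang. We also find the rate of convergence: on $n$ vertices, the optimal fractional ratio in random order is $2-(\log n)^{-2/3}$, up to a factor $O((\log\log n)^{2/3})$ in the second term. Both bounds rest on a tight result for adversarial arrivals in $s$ batches, where the optimal ratio is $2-\Theta(s^{-2/3})$.
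\end{abstract}

\section{Introduction}

In online vertex cover, the edges of a graph on a known vertex set are revealed one by one. An algorithm must keep them covered, and it may never discard a vertex it has bought. Buying both ends of each uncovered edge is $2$-competitive~\cite{DP05}, and Tang and Zhang~\cite{TZ26} recently proved that no fractional or randomized algorithm does better. Their adversary uses its control of the order to keep the optimal cover hidden. Does the factor $2$ survive when the order is uniformly random?

Experience with matching suggests that it should not. We write all ratios as numbers at least $1$. The fractional versions of the two problems have the same optimal ratio under adversarial edge arrivals, namely $2$~\cite{GKMSW19,TZ26}, and under general vertex arrivals, namely about $1.901$~\cite{WW15,Tang26,Lu26}. In random edge order, with the number of edges known, matching admits a constant ratio below $2$~\cite{GS17,FLY26}. For vertex cover in random order, we know of no earlier ratio below $2$ and no earlier lower bound approaching $2$.

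\paragraph{Our results.}
The factor $2$ survives. Let $\Gamma_{\rm ro}(n)$ be the optimal fractional ratio in random order on simple graphs with $n$ vertices. Let $\Gamma_{\rm b}(s)$ be the optimal fractional ratio when an adversary reveals the edges in $s$ batches. We prove
\[
2-O\!\left(\Big(\frac{\log\log n}{\log n}\Big)^{2/3}\right)\le\Gamma_{\rm ro}(n)\le 2-\Omega\!\left(\frac1{(\log n)^{2/3}}\right),
\qquad
\Gamma_{\rm b}(s)=2-\Theta(s^{-2/3}).
\]
The lower bounds hold on bipartite graphs, and each implies the theorem of~\cite{TZ26}. The upper bounds hold on all graphs. We do not close the $(\log\log n)^{2/3}$ gap in random order. Our algorithms come from a minimax argument and are not claimed to be efficient.

\paragraph{Reduction and proof idea.}
The batch lower bound builds on the blueprints of Assadi, Jiang, and Xiang~\cite{AJX26a,AJX26b}, who label vertices by random walks and match walks with mirrored maxima. We reveal the matching through cyclic shifts and pendant edges, as in~\cite{TZ26}. Our new distribution on walks loses only $O(N^{-2})$ in $O(N^3)$ steps.

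To impose the batch order on a random permutation, one would like to blow up the vertices and make early batches much denser than late ones. On its own this fails, because a few late edges arrive early and expose the optimal cover. We add decoy edges that are cheap to cover and make such a sample almost useless. They use moment matching, a tool from lower bounds for support-size estimation~\cite{RRSS09,WY19}.

For the upper bounds we follow the minimax approach of Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS26} and work against a known prior. Buying each vertex whose posterior probability of being in the optimum reaches $1/2$ gives ratio $2$. We correct this rule by a backward recursion, whose gain we bound by a multiscale martingale argument.

\paragraph{Relation to matching.}
The two problems separate in opposite directions in our two models. In random order, matching is easier by a constant. With batches, vertex cover is easier: the instance of Gamlath et al.~\cite{GKMSW19} with $s$ rounds forces ratio $2-O(1/s)$ for matching. So for large $s$, no algorithm can certify our batch ratio by a matching that it maintains online.

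\paragraph{Positive results in restricted settings.}
For $s$ batches, the best previous ratio we know is $2-2^{1-s}$, due to Lee and Singla~\cite{LS20}. Under adversarial edge arrivals, ratios below $2$ are also known for bounded degree~\cite{BST17} and for forests~\cite{BBD26,Bie26}.

\section{Preliminaries}

The vertex set $V$ is known, and the input is a simple graph on $V$ with at least one edge. A fractional algorithm maintains a coordinatewise nondecreasing vector $x\in[0,1]^V$ with $x_u+x_v\ge1$ for every revealed edge $uv$. Its cost $\ALG$ is the final value of $\sum_vx_v$. We write $\OPT$ for the value of a minimum fractional vertex cover. On bipartite graphs this is the size of a minimum vertex cover.

\paragraph{Arrival models.}
In the \emph{random-order} model, an adversary fixes the graph and its edges arrive in uniformly random order. An algorithm is $\Gamma$-competitive if $\E[\ALG]\le\Gamma\cdot\OPT$ on every graph. In the \emph{$s$-batch} model, an oblivious adversary also splits the edges into $s$ possibly empty batches. The algorithm knows $s$ and updates $x$ after seeing each whole batch.

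\paragraph{Randomization.}
Averaging a randomized integral or fractional algorithm over its coins gives a deterministic fractional algorithm with the same expected cost. It therefore suffices to prove lower bounds for deterministic fractional algorithms. Conversely, on bipartite graphs with known sides, threshold rounding makes a fractional algorithm integral at no expected cost~\cite{WW15}.

For fixed $V$, and fixed $s$ in the batch model, there are finitely many inputs. The deterministic fractional algorithms form a compact convex set on which expected cost is linear. By the minimax theorem, a $\Gamma$-competitive algorithm exists if, for every prior on inputs, some randomized algorithm that knows the prior has $\E[\ALG]\le\Gamma\,\E[\OPT]$. In random order, the prior is on graphs and the order remains uniform.

We write $x^+=\max\{x,0\}$ and $x^-=\max\{-x,0\}$. All implicit constants are absolute.

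\section{A Lower Bound in Random Order}

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(a)] For large $n$, every random-order algorithm has ratio at least $2-O((\log\log n/\log n)^{2/3})$ on some simple bipartite graph with $n$ vertices. This holds even if it is told the bipartition and the number of edges.
\item[(b)] On bipartite graphs, $\Gamma_{\rm b}(s)\ge2-O(s^{-2/3})$.
\end{enumerate}
\end{theorem}

\subsection{Proof Overview}

Both parts use the following weighted relative of a blueprint. Throughout, $Z$ is uniform in $\Z_C^s$, and $z_{\le t}$ denotes the first $t$ coordinates of $z$.

\begin{definition}[Certificate]\label{def:cert}
An \emph{$(s,C)$-certificate} on a bipartite vertex set $V_0$ assigns to each $z\in\Z_C^s$ a set $K(z)\subseteq V_0$ and weights $w_t(a,b;z)\ge0$, for each phase $t\in[s]$, left vertex $a$, and right vertex $b$. Let $w_t(v;z)$ be the total phase-$t$ weight of the pairs containing $v$. We require:
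\begin{enumerate}
\item The phase-$t$ weights depend only on $z_{\le t}$.
\item The set $K(z)$ meets every pair that has positive weight in some phase.
\item For all $v$ and $t$, we have $\E\big[\sum_{t'\ge t}w_{t'}(v;Z)\bigm|Z_{\le t}\big]\le1$. In particular, $w_t(v;z)\le1$.
\end{enumerate}
We set $\val=\E\sum_{t,a,b}w_t(a,b;Z)$ and $\cost=\E|K(Z)|$.
\end{definition}

\begin{lemma}\label{lem:batch}
Every $(s,C)$-certificate gives $\Gamma_{\rm b}(s)\ge\val/\cost$ on bipartite graphs.
\end{lemma}

\begin{proof}
In batch $t$, reveal all new pairs of positive phase-$t$ weight. Then $\E[\OPT]\le\cost$. Let $x^{(t)}$ be the solution after batch $t$, with $x^{(0)}=0$. Feasibility gives $\val\le\sum_v\E\sum_tw_t(v;Z)x_v^{(t)}$. Moreover,
\begin{equation}\label{eq:abel}
\sum_tw_t(v;Z)\,x^{(t)}_v=\sum_t\big(x_v^{(t)}-x_v^{(t-1)}\big)\sum_{t'\ge t}w_{t'}(v;Z).
\end{equation}
The $t$-th increment is nonnegative and determined by $Z_{\le t}$. By condition 3, the expectation of \eqref{eq:abel} is at most $\E x_v^{(s)}$. Hence $\val\le\E[\ALG]$.
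\end{proof}

It remains to build a good certificate and to simulate it in random order.

\begin{lemma}\label{lem:cert}
For large $s$, there is an $(s,s^2)$-certificate with $|V_0|=4s^{2s}$, $\cost\ge|V_0|/20$, and $\val\ge(2-O(s^{-2/3}))\cost$.
\end{lemma}

\subsection{The Random-Walk Construction}

Let $N$ be the largest even integer with $(N+1)^3\le s$. Put $\omega=\pi/(N+1)$ and $\sigma_j=\sin(j\omega)$, so that $\sigma_j=\sigma_{N+1-j}$.

A \emph{path} starts at position $1$ at some time in $[s]$, takes one step of $\pm1$ per time unit, and ends when it first reaches $0$ or $N$. It must end by time $s$. A walk of $l$ steps has \emph{weight} $(2\cos\omega)^{-l}$, and $\mu$ is the distribution on paths proportional to weight. A path has \emph{class} $(t,j)$ if it ends at $0$ and first attains its maximum $j$ at time $t$. Let $\mu(t,j)$ be the probability of this class, and let $\mu_\top$ be the probability of ending at $N$.

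\begin{lemma}\label{lem:walk}
We have $\mu_\top\ge1/5$ and $\sum_{t}\sum_{j=1}^{N-1}\min\{\mu(t,j),\mu(t,N-j)\}\ge2(1-\omega^2)\mu_\top$.
\end{lemma}

\begin{proof}
Consider the Markov chain on $[N]$ that starts at $1$ and moves from $i$ to $i\pm1$ with probability $\sigma_{i\pm1}/(2\sigma_i\cos\omega)$. Let $T_j$ be its hitting time of $j$, and let $F_j(l)=\Pr[T_j\le l]$. Note that $F_j(l)$ is nonincreasing in $j$. The transition probabilities telescope along a walk. Hence the walks of at most $l$ steps that start at $1$, avoid $0$, and stop on first reaching $j$ have total weight $(\sigma_1/\sigma_j)F_j(l)$.

Split a path of class $(t,j)$ at time $t$, and reflect its second part by $i\mapsto j+1-i$. This shows that the class has weight
\[
W(t,j)=\frac{\sigma_1^2}{\sigma_j\sigma_{j+1}}\,F_j(t-1)\,F_{j+1}(s-t).
\]
The first factor is invariant under $j\mapsto N-j$. Therefore
\begin{equation}\label{eq:mirror}
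W(t,j)\le W(t,N-j)\qquad\text{for }j\ge N/2.
\end{equation}
Since $\sigma_1/(\sigma_j\sigma_{j+1})=\cot(j\omega)-\cot((j+1)\omega)$, the first factors sum over $j\in[N-1]$ to $2\cos\omega\le2$. So the paths ending at $0$ have total weight at most $2s$.

The paths ending at $N$ have weight $W_\top=\sum_{l=0}^{s-1}F_N(l)\ge s-\E T_N$. The chain is the random walk with conductances $\sigma_i\sigma_{i+1}$. By symmetry, $\E T_N$ is half the commute time between $1$ and $N$. The commute-time identity and $\sigma_1\ge2/(N+1)$ give
\[
\E T_N=\sum_{i<N}\sigma_i\sigma_{i+1}\cdot\sum_{i<N}\frac1{\sigma_i\sigma_{i+1}}\le\frac{2N}{\sigma_1^2}\le\frac s2.
\]
Thus $W_\top\ge s/2$ and $\mu_\top\ge1/5$.

Reflecting a path after its first visit to $N/2$ preserves its weight, so $W_\top=\sum_t\sum_{j\ge N/2}W(t,j)$. Together with \eqref{eq:mirror}, this gives
\[
\sum_{t,j}\min\{W(t,j),W(t,N-j)\}=2W_\top-\sum_tW(t,N/2).
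\]
Finally, $\sigma_{N/2}=\sigma_{N/2+1}=\cos(\omega/2)$, so the last sum is at most $4s\sin^2(\omega/2)\le2\omega^2W_\top$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cert}]
Under $\mu$, a path is a time-dependent Markov chain. Let $p_t^*$ be the probability that it starts at time $t$, given that it has not started earlier. Let $p_t(j)$ be the probability that it steps up from position $j$ between times $t-1$ and $t$. This is a ratio of weights of continuations, so reflection gives $p_t(j)+p_t(N-j)=1$. If no continuation exists, we set both to $1/2$.

Let $C=s^2$ and identify $\Z_C$ with $\{0,\dots,C-1\}$. Each \emph{label} $a\in\Z_C^s$ defines a left path and a right path. Both start at the first $t$ with $a_t/C<p_t^*$. At a later time $t$, the left path steps up from $j$ if and only if $a_t/C<p_t(j)$. The right path steps down from $j$ if and only if $a_t/C<p_t(N-j)$. These rules never take a transition of probability zero, and they change each transition probability by at most $1/C$. For a uniform label, each of the two paths is therefore within total variation distance $1/s$ of $\mu$.

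For each $(t,j)$, match as many left labels of class $(t,j)$ as possible to right labels of class $(t,N-j)$. Let $\mathcal E^{(t)}$ be the set of pairs chosen for time $t$, and let $\mathcal E$ be the union of these sets. Then $\mathcal E$ is a matching and $\mathcal E^{(s)}$ is empty.

The set $V_0$ consists of vertices $L(x)$ and $R(x)$ for $x\in\Z_C^s$, and a private leaf for each of them on the opposite side. Under the shift $z$, the vertex $L(x)$ carries the left path of the label $x-z$, and $R(x)$ carries its right path. Let $K(z)$ be the set of vertices whose path ends at $N$. For each $(a,b)\in\mathcal E^{(t)}$ and $c\in\Z_C^{s-t}$, add weight $C^{t-s}$ in phase $t$ to the pair
\[
\big(L((a+z)_{\le t}\circ c),\;R((b+z)_{\le t}\circ c)\big),
\]
where $\circ$ is concatenation. In phase $s$, give weight $1$ to the pair formed by each vertex of $K(z)$ and its leaf.

Condition 1 of Definition~\ref{def:cert} is immediate. The two vertices in the displayed pair have labels $a_{\le t}\circ c'$ and $b_{\le t}\circ c'$ for a common $c'$. Their paths are at $j$ and $N-j$ at time $t$ and move in opposite directions afterwards. One of them therefore ends at $N$, which proves condition 2.

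For $t<s$, the weight $w_t(L(x);Z)$ is the probability, given $Z_{\le t}$, that the left label $x-Z$ is matched in $\mathcal E^{(t)}$. For $t=s$, it indicates that the left path of this label ends at $N$. These $s$ events are disjoint, so condition 3 holds for $L(x)$. The same argument applies to $R(x)$, and leaves have total weight at most $1$.

By Lemma~\ref{lem:walk}, we have $\cost=(2\mu_\top\pm2/s)C^s\ge C^s/5$ and $|\mathcal E|\ge(2(1-\omega^2)\mu_\top-O(1/s))C^s$. The claim follows from $\val=|\mathcal E|+\cost$ and $\omega^2=O(s^{-2/3})$.
\end{proof}

\subsection{The Decoy Construction}

Fix the certificate of Lemma~\ref{lem:cert}, and set
\[
k=s^2,\quad H=8s^5,\quad\Lambda=Hk^2,\quad D=s^4,\quad Q=4D\Lambda,\quad M=sD(\Lambda Q)^s,\quad\tau_t=Q^{t-s}.
\]
The next lemma provides a noisy copy of a symbol. The copy is almost always correct, yet its low moments carry no information about the symbol.

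\begin{lemma}\label{lem:decoy}
For each $c\in\Z_C$, there is a distribution $\pi_c$ on pairs $(c',\theta)\in\Z_C\times[1,\Lambda]$ with the following properties.
\begin{enumerate}
\item We have $\Pr[\theta=1]\ge1-s^{-3}$, and $\theta=1$ implies $c'=c$.
\item For all $c''\in\Z_C$ and $1\le j\le k$, the moment $\E\big[\theta^j\one[c'=c'']\big]$ does not depend on $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Interpolate the polynomial $\theta^j$ at the nodes $Hi^2$, $0\le i\le k$, and evaluate at $1$. For $1\le j\le k$, this gives $1=\sum_{i=1}^k\alpha_i(Hi^2)^j$. The Lagrange coefficients $\alpha_i$ do not depend on $j$ and satisfy
\[
|\alpha_i|\le\frac1{Hi^2}\prod_{l\in[k]\setminus\{i\}}\frac{l^2}{|i^2-l^2|}=\frac1{Hi^2}\cdot\frac{2(k!)^2}{(k-i)!\,(k+i)!}\le\frac2{Hi^2}.
\]
Put mass $1$ on $(c,1)$, and mass $|\alpha_i|-\alpha_i\one[c'=c]$ on $(c',Hi^2)$ for each $c'\in\Z_C$ and $i\in[k]$. The masses of the second kind sum to at most $4(C+1)/H\le s^{-3}$. For every $c''$, the $j$-th moment equals $\sum_i|\alpha_i|(Hi^2)^j$. The total mass does not depend on $c$, so normalizing proves the lemma.
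\end{proof}

We now define a random graph, given $Z=z$. Replace each vertex of $V_0$ by $M$ numbered copies, for a total of $n_1=M|V_0|=\exp(O(s\log s))$ copies. A pair of copies is \emph{reserved for phase $t$} if the left number minus the right number is $t$ modulo $s$. Each copy inherits the weights $w_t(v;z)$ of its original. Independently for each phase $t$ and each copy $u$ of a left vertex $a$, do the following.
\begin{enumerate}
\item Draw $(z'_1,\theta_1),\dots,(z'_t,\theta_t)$ in turn. The $i$-th pair is drawn from $\pi_{z_i}$ if $\theta_1=\dots=\theta_{i-1}=1$, and from $\pi_0$ otherwise. Let $\theta=\theta_1\cdots\theta_t$. Call $(u,t)$ \emph{honest} if $\theta=1$, in which case $z'=z_{\le t}$.
\item For each right vertex $b$ and each copy $v$ of $b$ with $(u,v)$ reserved for phase $t$, include the edge $uv$ independently with probability
\[
\theta\cdot\frac{sD}{M\tau_t}\cdot w_t(a,b;z').
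\]
This is at most $1$ by the choice of $M$.
\end{enumerate}
Finally, add a new center and $n_1^6$ further vertices. Join the center to a uniformly random subset of these vertices, of the size that makes the total number of edges exactly $n_1^6$.

The graph is simple and bipartite. It is covered by the copies of $K(z)$, the center, and the left copies that are dishonest in some phase. Each left copy makes at most $s^2$ draws, so
\begin{equation}\label{eq:opt}
\E[\OPT]\le M\cost+n_1/s+1.
\end{equation}

\subsection{Analysis}

Generate the random order by giving each edge an independent uniform arrival time in $[0,1]$. Let $O_t$ be the list of edges that arrive by time $\tau_t$, together with their times.

\begin{lemma}\label{lem:hide}
For large $s$, if $z_{\le t}=z^*_{\le t}$, then the laws of $O_t$ under $z$ and $z^*$ are within total variation distance $s^{-2}$.
\end{lemma}

\begin{proof}
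We may assume $t<s$, so $\tau_t\le1/2$. Given the set of visible edges, their times are independent and uniform on $[0,\tau_t]$. It therefore suffices to compare the sets.

Suppose that $m'\le n_1^2$ edges lie outside the star. The visible leaves of the star form a uniformly random set of size $\mathrm{Bin}(n_1^6-m',\tau_t)$. Adding one trial to $\mathrm{Bin}(l,\tau_t)$ changes its law by $\tau_t$ times its largest point probability, which is $O(l^{-1/2})$. So, up to an error $O(1/n_1)$, the visible star has a fixed law and is independent of the other edges.

Let $\mathcal N$ be the set of visible phase-$t'$ neighbors of a left copy $u$. Given the shift, these sets are independent over the pairs $(u,t')$. If $t'\le t$, then $\mathcal N$ has the same law under $z$ and $z^*$.

Let $t'>t$. The first $t$ draws have the same law under both shifts, so condition on them. If one of them has $\theta_i\ne1$, nothing afterwards depends on the shift. Otherwise $\theta\le\Lambda^{t'-t}$. Given all the draws, the elements of $\mathcal N$ then appear independently, with probabilities summing to at most
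\[
\theta D\tau_t/\tau_{t'}\le D(\Lambda/Q)^{t'-t}\le1/4.
\]
Hence $\sum_{|B|=j}\Pr[B\subseteq\mathcal N]\le4^{-j}$. Also, $\Pr[B\subseteq\mathcal N]=\E[\theta^{|B|}\Phi_B(z')]$ for a function $\Phi_B$ that does not depend on the shift. For $1\le|B|\le k$, apply Lemma~\ref{lem:decoy} to draws $t',t'-1,\dots,t+1$ in turn. It shows that this expectation is the same under $z$ and $z^*$. By inclusion--exclusion,
\[
\Pr[\mathcal N=A]=\sum_{B\supseteq A}(-1)^{|B\setminus A|}\Pr[B\subseteq\mathcal N].
\]
The two laws of $\mathcal N$ are therefore within distance $\sum_{j>k}2^j4^{-j}=2^{-k}$. The total error is at most $n_1s2^{-s^2}+O(1/n_1)\le s^{-2}$.
\end{proof}

\begin{lemma}\label{lem:alg}
Every algorithm has $\E[\ALG]\ge(1-s^{-2})M\val-2n_1/s$.
\end{lemma}

\begin{proof}
Let $x^{(t)}$ be the solution at time $\tau_t$, with $x^{(0)}=0$. Let $E_t$ be the set of edges that come from honest pairs $(u,t)$ and arrive by time $\tau_t$. Let $d_t(v)$ be the degree of a copy $v$ in $E_t$. Each pair $(u,t)$ is honest with probability at least $1-s^{-2}$, so $\sum_t\E|E_t|\ge(1-s^{-2})DM\val$.

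Given $Z$ and all the draws, $d_t(v)$ is a sum of independent indicators with mean at most $Dw_t(v;Z)\le D$. Thus $\E(d_t(v)-Dw_t(v;Z))^+\le\sqrt D$. Feasibility gives $|E_t|\le\sum_vd_t(v)x_v^{(t)}$, and hence
\[
(1-s^{-2})M\val\le\sum_v\E\sum_tw_t(v;Z)x_v^{(t)}+n_1/s.
\]
The increment $\Delta=x^{(t)}_v-x_v^{(t-1)}\in[0,1]$ is a function of $O_t$. Lemma~\ref{lem:hide} gives $\E[\Delta\mid Z]\le\E[\Delta\mid Z_{\le t}]+s^{-2}$. By condition 3 of Definition~\ref{def:cert}, the $t$-th term on the right of \eqref{eq:abel} has expectation at most $\E\Delta+s^{-2}$. Summing over $t$ and $v$ proves the lemma.
\end{proof}

\subsection{Proof of the Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Part (b) follows from Lemmas~\ref{lem:batch} and~\ref{lem:cert}. For part (a), take the largest $s$ with $n_1^6+n_1+1\le n$ and add isolated vertices. Then $s=\Omega(\log n/\log\log n)$. Since $M\cost\ge n_1/20$, inequality~\eqref{eq:opt} and Lemmas~\ref{lem:cert} and~\ref{lem:alg} give $\E[\ALG]\ge(2-O(s^{-2/3}))\E[\OPT]$. Some graph in the support attains this ratio. All graphs in the support have the same bipartition and the same number of edges.
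\end{proof}

\section{Algorithms with the Optimal Exponent}

\begin{theorem}\label{thm:upper}
On every vertex set of size $n\ge2$, there is
\begin{enumerate}
\item[(a)] a fractional random-order algorithm with ratio $2-\Omega((\log n)^{-2/3})$ that is not told the number of edges, and
\item[(b)] for every $s\ge1$, a fractional $s$-batch algorithm with ratio $2-\Omega(s^{-2/3})$.
\end{enumerate}
\end{theorem}

\subsection{Proof Overview}

Fix a prior. We work in the bipartite double cover, where each vertex $v$ has copies $v_L,v_R$ and each edge $uv$ becomes the two disjoint edges $u_Lv_R$ and $v_Lu_R$. Its minimum vertex cover has size $2\,\OPT$. A vertex cover $S$ of the double cover gives a fractional cover of the input of value $|S|/2$. It thus suffices to give an integral algorithm on the double cover. Fix a minimum cover for each input, and let $X_v\in\{0,1\}$ indicate whether the copy $v$ belongs to it.

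Each copy receives a \emph{score} $f_t(y)$ at every level $y\in[-1,1]$. The algorithm draws a uniform $Y\in[-1,1]$ and assigns level $y_v=Y$ to left copies and $y_v=-Y$ to right copies. It buys a copy once its score at its level is nonpositive.

The scores are the posterior expectations of $1-2X_v-\epsilon y$, corrected at each step by a transfer from low levels to high levels. The tilt $-\epsilon y$ costs $O(\epsilon^2)$, and a total transfer $\Psi$ saves $\epsilon\Psi/2$. The main task is to show that $s$ steps force $\Psi$ to be of order at least $s^{-1/3}\,\E X_v$.

\subsection{The Score Construction}

Let $\F_0\subseteq\dots\subseteq\F_s$ be a filtration of a finite probability space with $\F_0$ trivial, and write $\E_t=\E[\,\cdot\mid\F_t]$. Let $\kappa$ be a sufficiently large absolute constant. Let $r$ be the largest integer power of $2$ that is at most $1/(\kappa s^{1/3})$, and put
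\[
\epsilon=r/\kappa,\qquad\eta(b)=\tfrac1{12}\min\{b,r\sqrt b\}\quad(b\ge0).
\]
Note that $\eta(b)\ge rb/24$ for $b\le2$.

Let $X\in\{0,1\}$ be $\F_s$-measurable, and put $q_t=\E_tX$ and $q=q_0$. We define $f_t=f_t^X$ backwards, starting from $f_s(y)=1-2X-\epsilon y$. For $t<s$, let
\[
A_t(y)=\E_t\,\eta(f_{t+1}(y)^+),\qquad B_t(y)=\E_t\,\eta(f_{t+1}(y)^-).
\]
The solutions $P\in[-1,1]$ of $\int_{-1}^PA_t=\int_P^1B_t$ form a nonempty closed interval. Let $P_t$ be its midpoint, and set
\[
J_t(y)=B_t(y)\one[y>P_t]-A_t(y)\one[y<P_t],\qquad f_t=\E_tf_{t+1}+J_t.
\]
Thus $\int_{-1}^1J_t=0$. Finally, let $g_t(y)=f_t(y)+\epsilon y$ and $a_t(y)=f_t(y)^+/(1-\epsilon y)$.

\begin{lemma}\label{lem:score}
\begin{enumerate}
\item[(a)] The function $g_t$ is nondecreasing, $|g_t|\le1$, and $\int_{-1}^1(1-g_t)=4q_t$. In particular, $a_t\le1$.
\item[(b)] We have $a_t\le\E_ta_{t+1}$ and $|f_t|\le\E_t|f_{t+1}|$.
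\item[(c)] If $X+X'\ge1$ throughout an atom of $\F_t$, then $f_t^X(y)+f_t^{X'}(-y)\le0$ on that atom for all $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_-(x)=x-\eta(x^+)$, $\chi_0(x)=x$, and $\chi_+(x)=x+\eta(x^-)$. These maps are nondecreasing and $1$-Lipschitz, they send $x$ to a point between $0$ and $x$, and $\chi_-\le\chi_0\le\chi_+$. We have $f_t(y)=\E_t\chi(f_{t+1}(y))$, where $\chi$ is $\chi_-$, $\chi_0$, or $\chi_+$ according as $y<P_t$, $y=P_t$, or $y>P_t$. This gives (b).

The same formula shows that the recursion preserves the bounds $-1-\epsilon y\le f(y)\le1-\epsilon y$. It also preserves the inequality $f(y')\ge f(y)-\epsilon(y'-y)$ for $y'\ge y$. Together with $\int J_t=0$, this gives (a).

For (c), the symmetry of the recursion gives $f_t^{1-X}(y)=-f_t^X(-y)$. Next, raising $f_{t+1}$ pointwise raises $A_t$ and lowers $B_t$. It therefore lowers $P_t$ and raises $f_t$. The values on an atom depend only on the restriction of $X$ to that atom. By induction, $X\ge1-X'$ on the atom implies $f_t^X(y)\le f_t^{1-X'}(y)=-f_t^{X'}(-y)$ there.
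\end{proof}

The next lemma bounds the probability that a copy is bought.

\begin{lemma}\label{lem:key}
For every $X$, we have $\frac12\int_{-1}^1(1-a_0)\le(2-\epsilon^2)\,q$.
\end{lemma}

\subsection{Analysis}

We now prove Lemma~\ref{lem:key}. It is trivial for $q>2/3$, so assume $q\le2/3$. Sums over $t$ run from $0$ to $s-1$. Since $g_s$ is constant and $\int J_t=0$,
\[
\Psi:=\int_{-1}^1y\,g_0(y)\,dy=\sum_t\E\int_{-1}^1|y-P_t|\,|J_t(y)|\,dy\ge0.
\]
We have $1-a_0\le(1-g_0)/(1-\epsilon y)\le(1-g_0)(1+\epsilon y+2\epsilon^2)$. Integrating gives
\[
\tfrac12\int_{-1}^1(1-a_0)\le2q+4\epsilon^2q-\epsilon\Psi/2.
\]
It therefore suffices to show $\Psi\ge10\epsilon q$. \emph{For the rest of this subsection, suppose that $\Psi<10\epsilon q$.}

\paragraph{Local time.}
Let $\ell_t(y)=\E_t|f_{t+1}(y)|-|f_t(y)|\ge0$. We claim that
\begin{equation}\label{eq:total}
q/2\le\sum_t\E\,\ell_t(y)\le3q\qquad\text{for }|y|\le1/2.
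\end{equation}
The function $\bar g=f_0-\E f_s=g_0-(1-2q)$ is nondecreasing and has integral zero. If it changes sign at $y_0$, then $\Psi=\int|y-y_0||\bar g(y)|\,dy$. Monotonicity now gives $|\bar g(y)|\le8\Psi$ for $|y|\le1/2$. The sum in \eqref{eq:total} equals $\E|f_s(y)|-|f_0(y)|$, so it is within $80\epsilon q$ of
\[
\E|f_s(y)|-|\E f_s(y)|=2\min\{(1-q)(1-\epsilon y),\,q(1+\epsilon y)\}.
\]
Since $1-q\ge q/2$ and $\epsilon$ is small, \eqref{eq:total} follows. We will contradict its lower bound. Little local time accumulates where $g_t$ is steep, and $s$ steps are too few to accumulate it elsewhere.

\paragraph{Smoothed slopes.}
Let $r_i=2^{-i-3}$ for $i\ge0$, and define $I$ by $r_I=r$. Let the variables $U_i$ be uniform on $[-r_i,r_i]$, independent of each other and of everything else. Let $\rho_i$ be the density of $\sum_{j\ge i}U_j$. It is smooth, symmetric, and supported on $[-2r_i,2r_i]$. For $|y|<3/4$, define
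\[
h_{t,i}(y)=\int_{-1}^1\rho_i'(y-z)g_t(z)\,dz\ge0,\qquad\delta_{t,i}=h_{t,i}-\E_th_{t+1,i}.
\]
Thus $h_{t,i}$ is the derivative of $\rho_i*g_t$, and $h_{s,i}=0$. We use three facts, the first two for $|y|\le1/2$:
\begin{align}
h_{t,i}(y)&=\E_{U_i}\,h_{t,i+1}(y+U_i),\label{eq:avg}\\
g_t(y+r_i)-g_t(y-r_i)&\le4r_ih_{t,i}(y),\label{eq:osc}\\
\sum_t\E\int_{-1/2}^{1/2}|\delta_{t,i}(y)|\,dy&\le2\Psi/r_i^2.\label{eq:drift}
\end{align}
The first follows from the definition of $\rho_i$. For the second, let $\zeta=\sum_{j>i}U_j$, which is symmetric and satisfies $|\zeta|\le r_i$. Then
\[
2r_ih_{t,i}(y)=\E_\zeta\big[g_t(y+r_i+\zeta)-g_t(y-r_i+\zeta)\big].
\]
The bracket is at least $g_t(y+r_i)-g_t(y)$ when $\zeta\ge0$, and at least $g_t(y)-g_t(y-r_i)$ when $\zeta\le0$. For the third, $\int J_t=0$ gives
\[
\delta_{t,i}(y)=\int_{-1}^1\big(\rho_i'(y-z)-\rho_i'(y-P_t)\big)J_t(z)\,dz.
\]
The difference in parentheses has $L^1$ norm in $y$ at most $|z-P_t|\,\|\rho_i''\|_1$. Placing one derivative on each of the densities of $U_i$ and $U_{i+1}$ gives $\|\rho_i''\|_1\le1/(r_ir_{i+1})=2/r_i^2$.

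\begin{lemma}\label{lem:steep}
For $0\le j\le I$,
\[
\sum_t\E\int_{-1/4}^{1/4}\ell_t(y)\one[h_{t,j}(y)>r_j]\,dy=O\big(q\sqrt{\epsilon/r_j}\big).
\]
\end{lemma}

\begin{proof}
Let $\varphi(x)=\min\{1,x^+/r_j\}$. It is the derivative of a nonnegative convex function $\Phi$ that vanishes on $(-\infty,0]$. Hence every adapted process $(R_t)$ with $R_s\le0$ satisfies
\begin{equation}\label{eq:convex}
\sum_t\E\big[\varphi(R_t)\,\E_t(R_{t+1}-R_t)\big]\le\E\Phi(R_s)-\Phi(R_0)\le0.
\end{equation}
Let $Y_0$ be an independent uniform point of $[-1/4,1/4]$, and let $Y_{i+1}=Y_i+U_i$. Then $|Y_i|\le1/2$. The density of $Y_i$ is at most $2$ everywhere and at least $1$ on $[-1/4,1/4]$. It therefore suffices to bound $\beta_j$, where
\[
\beta_i=\sum_t\E\big[\ell_t(Y_i)\,\varphi(h_{t,i}(Y_i))\big].
\]
Below we apply \eqref{eq:convex} for fixed values of the $Y_i$ and then average over them.

For the base case, let $\lambda=\sqrt{\epsilon/r_j}$ and $R_t=h_{t,0}(Y_0)+\lambda r_j(|f_t(Y_0)|-2)$. Then $R_s\le0$ and $\varphi(R_t)\ge\varphi(h_{t,0}(Y_0))-2\lambda$. Moreover, $\E_t(R_{t+1}-R_t)=\lambda r_j\ell_t(Y_0)-\delta_{t,0}(Y_0)$. So \eqref{eq:total}, \eqref{eq:drift}, and \eqref{eq:convex} give
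\[
\beta_0\le6\lambda q+O(\Psi/(\lambda r_j))=O(\lambda q).
\]

For $i<j$, let $\lambda=\sqrt{\epsilon/r_i}\le1$, write $y=Y_i$ and $y'=Y_{i+1}$, and set
\[
R_t=h_{t,i+1}(y')+\lambda\left(h_{t,i}(y)+\frac{|f_t(y')|-|f_t(y)|-\epsilon r_i}{4r_i}\right).
\]
By \eqref{eq:osc}, we have $|f_t(y')-f_t(y)|\le4r_ih_{t,i}(y)+\epsilon r_i$. Hence
\[
h_{t,i+1}(y')-\lambda\epsilon/2\le R_t\le h_{t,i+1}(y')+2\lambda h_{t,i}(y),
\]
and in particular $R_s\le0$. Also,
\[
\E_t(R_{t+1}-R_t)=\frac\lambda{4r_i}\big(\ell_t(y')-\ell_t(y)\big)-\delta_{t,i+1}(y')-\lambda\delta_{t,i}(y).
\]
Now \eqref{eq:drift} and \eqref{eq:convex} give
\[
\sum_t\E[\ell_t(y')\varphi(R_t)]\le\sum_t\E[\ell_t(y)\varphi(R_t)]+O(\Psi/(\lambda r_i)).
\]
On the left, $\varphi(R_t)\ge\varphi(h_{t,i+1}(y'))-\lambda$, because $\epsilon\le r_j$. On the right, $\ell_t(y)$ does not depend on $U_i$. Since $\varphi$ is concave on $[0,\infty)$, equation~\eqref{eq:avg} gives
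\[
\E_{U_i}\varphi(R_t)\le\varphi\big((1+2\lambda)h_{t,i}(y)\big)\le\varphi(h_{t,i}(y))+2\lambda.
\]
By \eqref{eq:total}, we conclude that $\beta_{i+1}\le\beta_i+O(q\sqrt{\epsilon/r_i})$. These errors form a geometric series with sum $O(q\sqrt{\epsilon/r_j})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
For a random function $G_t(y)$, write $\langle G\rangle=\sum_t\E\int_{-1/4}^{1/4}G_t(y)\,dy$. By \eqref{eq:total}, we have $\langle\ell\rangle\ge q/4$. Call $(t,y)$ \emph{tame} if $h_{t,i}(y)\le r_i$ for all $i\le I$. This event is in $\F_t$. By Lemma~\ref{lem:steep}, the other pairs contribute $O(q/\sqrt\kappa)$ to $\langle\ell\rangle$.

Define the overshoot $o_t(y)\in[0,2]$ as $f_{t+1}(y)^-$ for $y>P_t$, and as $f_{t+1}(y)^+$ for $y<P_t$. Then $|J_t|=\E_t\eta(o_t)$. We also have $\ell_t\le2\E_to_t$, because $f_t\ge\E_tf_{t+1}$ above $P_t$ and $f_t\le\E_tf_{t+1}$ below it. We will show that $\langle o\,\one[\text{tame}]\rangle=O(q/\kappa)$, which is a contradiction for large $\kappa$. Note that $\Psi/r<10q/\kappa$.

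\emph{Small overshoots.} If $o_t(y)<16r^2$, then $o_t(y)\le48\eta(o_t(y))$. So it suffices to bound $\langle|J|\,\one[\text{tame}]\rangle$. The points with $|y-P_t|\ge r$ contribute at most $\Psi/r$.

Suppose that $(t,y)$ is tame and $|y-P_t|<r$. As in Lemma~\ref{lem:score},
\[
g_t(y+r)\ge\E_t\chi_+(f_{t+1}(y))+\epsilon y,\qquad g_t(y-r)\le\E_t\chi_-(f_{t+1}(y))+\epsilon y.
\]
Subtracting and using \eqref{eq:osc} gives $\E_t\eta(|f_{t+1}(y)|)\le4r^2$. Hence $|J_t(y)|\le4r^2$ and $|f_t(y)|\le\E_t|f_{t+1}(y)|\le96r$. In particular $g_t(y)\le1/2$, so $q_t\ge1/16$ by Lemma~\ref{lem:score}(a). This last event has probability at most $16q$. These points therefore contribute at most
\[
s\cdot16q\cdot2r\cdot4r^2\le128q/\kappa^3.
\]

\emph{Large overshoots.} Otherwise, let $i\le I$ be the least index with $16r_i^2\le o_t(y)$. Then $o_t(y)\le128r_i^2$. There are two cases.

If $h_{t+1,i}(y)>2r_i$, then $o_t(y)\le128r_i(h_{t+1,i}(y)-r_i)^+$. Abbreviating $h_t=h_{t,i}(y)$, we have
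\[
\one[h_t\le r_i](h_{t+1}-r_i)^+\le(h_{t+1}-r_i)^+-(h_t-r_i)^+-\one[h_t>r_i](h_{t+1}-h_t).
\]
Sum over $t$, take expectations, and integrate over $y$. Since $h_s=0$, inequality~\eqref{eq:drift} bounds the result by $2\Psi/r_i^2$. The tame pairs in this case thus contribute $O(\sum_{i\le I}\Psi/r_i)=O(\Psi/r)$.

If $h_{t+1,i}(y)\le2r_i$, let $y'$ be the point at distance $r_i$ from $y$ in the direction away from $P_t$. By \eqref{eq:osc}, we have $o_t(y')\ge o_t(y)-8r_i^2\ge r_i^2$. For fixed $i$, the map $y\mapsto y'$ is injective and preserves length. So this case contributes at most
\[
128\sum_t\E\int_{-1}^1\sum_{i\le I}r_i^2\,\one\Big[r_i\le\min\big\{|y'-P_t|,\sqrt{o_t(y')}\big\}\Big]\,dy'.
\]
The inner sum vanishes unless $o_t(y')\ge r^2$. In that case it is at most
\[
\tfrac43|y'-P_t|\sqrt{o_t(y')}=16|y'-P_t|\,\eta(o_t(y'))/r.
\]
The total is again $O(\Psi/r)$. This gives the contradiction, so $\Psi\ge10\epsilon q$.
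\end{proof}

\subsection{Proof of the Upper Bound}

Write $f_t^v$ and $a_t^v$ for the functions defined by $X_v$. At \emph{checkpoint} $t=0,\dots,s$, the algorithm buys every copy $v$ with $f_t^v(y_v)\le0$. Let $\Pi_t$ be the sum of $a_t^v(y_v)$ over the copies not yet bought. Purchases at checkpoint $t$ remove only zero terms from $\Pi_t$. The final set $S$ satisfies $|S|\le2n-\Pi_s$, and Lemma~\ref{lem:key} gives $2n-\E\Pi_0\le(2-\epsilon^2)\E\sum_vX_v$. Hence
\begin{equation}\label{eq:final}
\E|S|\le(2-\epsilon^2)\,\E\sum_vX_v+\sum_{t<s}\E[\Pi_t-\Pi_{t+1}].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(b)]
Let $\F_t$ be generated by the first $t$ batches. If an edge $uv$ has arrived by batch $t$, then $X_u+X_v\ge1$ on the current atom. By Lemma~\ref{lem:score}(c), the edge is covered after checkpoint $t$. By Lemma~\ref{lem:score}(b), we have $\E\Pi_t\le\E\Pi_{t+1}$. So \eqref{eq:final} gives ratio $2-\epsilon^2=2-\Omega(s^{-2/3})$.
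\end{proof}

For random order, let $\gamma=1/(64\kappa^2)$, $j_0=0$, and $j_{t+1}=j_t+1+\lfloor\gamma j_t\rfloor$. Let $s=O(\log n)$ be the least index with $j_s\ge n^2$. Let $\F_t$ be generated by the first $j_t$ arrivals, or by all arrivals if there are fewer. Checkpoint $t$ is run after arrival $j_t$. If the input ends earlier, we run the remaining checkpoints in the analysis, which only enlarges $S$.

\emph{Round $t$} consists of the arrivals between checkpoints $t$ and $t+1$. Whenever an uncovered edge arrives, the algorithm buys a uniformly random endpoint, as in Pitt's algorithm~\cite{Pitt85}. This keeps the solution feasible. Let $d_{v,t}$ be the number of edges of round $t$ at $v$ that are uncovered at the start of the round. The following lemma is the only place where the order must be random.

\begin{lemma}\label{lem:degree}
For every copy $v$ and every $l\ge1$, we have $\sum_t\E\binom{d_{v,t}}l\le2^{l+1}\gamma^{l-1}\Pr[v\in S]$.
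\end{lemma}

\begin{proof}
Fix the graph. Let $S^i$ be the set bought just before arrival $i+1$, or the final set if there is no such arrival. Let $p_l(i)$ be the probability that $v\notin S^i$ and that each of the arrivals $i+1,\dots,i+l$ exists and brings an edge at $v$ not covered by $S^i$. The remaining order is uniform, so any other $l$ existing positions after $i$ give the same probability.

Use the positions $i+2,\dots,i+l+1$. If arrival $i+1$ also brings such an edge, then it buys $v$ with probability $1/2$. Therefore
\[
e_l(i):=p_l(i)-p_l(i+1)\ge p_{l+1}(i)/2\qquad(l\ge0).
\]
Let $\Sigma_l=\sum_{i\ge0}\binom{i+1}le_l(i)$. Then $\Sigma_0\le\Pr[v\in S]$. For $l\ge1$, summation by parts gives
\[
\Sigma_l=\sum_i\binom i{l-1}p_l(i)\le2\sum_i\binom i{l-1}e_{l-1}(i)\le2\Sigma_{l-1}.
\]
So $\Sigma_l\le2^l\Pr[v\in S]$.

We have $\E\binom{d_{v,t}}l\le\binom{j_{t+1}-j_t}lp_l(j_t)$ and $p_l(j_t)=\sum_{i\ge j_t}e_l(i)$. For each $i$,
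\[
\sum_{t:\,j_t\le i}\binom{j_{t+1}-j_t}l\le\sum_{t:\,j_t\le i}\frac{j_{t+1}-j_t}l\,\gamma^{l-1}\binom i{l-1}\le2\gamma^{l-1}\binom{i+1}l.
\]
Hence the sum in the lemma is at most $2\gamma^{l-1}\Sigma_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(a)]
Fix a round $t$. All sums below are over the copies not bought at its start. Put
\[
\alpha_v=a_{t+1}^v(y_v),\qquad\phi_v=f_{t+1}^v(y_v)^-,\qquad b_v=\frac{\phi_v}{1+\epsilon y_v}.
\]
Condition on the whole input sequence, on $Y$, and on the coins of earlier rounds. This fixes these numbers and the degrees $d_{v,t}$. Let $\xi_v$ be the conditional probability that $v$ is bought during the round. Then $\xi_v\le1-2^{-d_{v,t}}$, and
\[
\xi_v=\tfrac12\sum_{e\ni v}\Pr[e\text{ is uncovered on arrival}],
\]
where $e$ ranges over the edges of the round. For each such edge $uv$, Lemma~\ref{lem:score}(c) gives $\alpha_u\le b_v$ and $\alpha_v\le b_u$. Hence $\sum_v\xi_v\alpha_v\le\sum_v\xi_vb_v$. Removing the conditioning, we obtain
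\[
\E\Pi_{t+1}=\E\sum_v(1-\xi_v)\alpha_v\ge\E\sum_v\big(\alpha_v-b_v+2^{-d_{v,t}}b_v\big).
\]

Each copy in these sums has $0<f_t^v(y_v)\le\E_t[f_{t+1}^v(y_v)+\eta(\phi_v)]$. Divide by $1-\epsilon y_v$, and use $b_v-\phi_v/(1-\epsilon y_v)\le3\epsilon\phi_v\le\eta(\phi_v)$. This gives
\[
\E\Pi_t\le\E\sum_v\big(\alpha_v-b_v+3\eta(\phi_v)\big).
\]
Since $b_v\ge\phi_v/2$, a copy with $d_{v,t}=d$ contributes at most
\[
\tfrac14\min\{\phi_v,r\sqrt{\phi_v}\}-2^{-d-1}\phi_v
\]
to the difference of the two bounds. This is nonpositive for $d\le1$. For $d\ge2$, maximizing over $\phi_v$ bounds it by $r^22^d/32\le r^2\sum_{l\ge2}\binom dl$. By Lemma~\ref{lem:degree},
\[
\sum_{t<s}\E[\Pi_t-\Pi_{t+1}]\le r^2\sum_{l\ge2}2^{l+1}\gamma^{l-1}\,\E|S|\le16\gamma r^2\,\E|S|=\frac{\epsilon^2}4\,\E|S|.
\]
Substituting into \eqref{eq:final} gives $\E|S|\le(2-\epsilon^2/2)\,\E\sum_vX_v$. Since $\epsilon^2=\Omega((\log n)^{-2/3})$, the minimax theorem completes the proof.
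\end{proof}

\section*{Declaration on the Use of AI Tools}

This manuscript was produced by an AI system. Its proofs have not been independently refereed or machine-checked.

\end{document}
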